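# Morse boundaries and curtain models of CAT(0) groups depend on the CAT(0) space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group acting geometrically on continuum many CAT(0) spaces whose Morse boundaries, with the visual topology, are pairwise non-homeomorphic. The same holds for all their sublinearly Morse boundaries, and their curtain models are pairwise non-quasi-isometric. This answers questions of Cashen and of Petyt, Spriano and Zalloum. We also obtain a two-dimensional CAT(0) group with no largest acylindrical action.

## 1. Introduction

Let $X$ be a proper CAT(0) space. Croke and Kleiner [CK] showed that a group acting geometrically on $X$ does not determine the visual boundary $\partial X$. Wilson [Wi] showed that uncountably many boundaries can occur. The Morse boundary $\partial_M X$ [CS] and the sublinearly Morse boundaries $\partial_\kappa X$ [QR] are designed to avoid this problem by keeping only the hyperbolic directions. For every sublinear function $\kappa\ge 1$,
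$$\partial_M X\subseteq \partial_\kappa X\subseteq \partial X .$$
Quasi-isometries induce bijections of these subsets, which are homeomorphisms for certain finer topologies. Throughout this paper, **all boundaries carry the visual topology** inherited from $\partial X$. The problem is whether this topology is an invariant of a CAT(0) group.

### Previous results

* Cashen [Ca] found quasi-isometric CAT(0) spaces with non-homeomorphic Morse boundaries. They are not cocompact. He asked whether a quasi-isometry of cocompact CAT(0) spaces must induce a homeomorphism of Morse boundaries, and whether the boundaries must at least be homeomorphic.
* Abbott and Incerti-Medici [AI] proved that the equivariant bijection of $\kappa$-boundaries is a homeomorphism for any two cocompact cubulations of a group that admit factor systems. Their proof uses largest acylindrical actions. Relatedly, quasi-isometries of well-behaved hierarchically hyperbolic groups descend to their maximal hyperbolic spaces [GHPRS].
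* Petyt, Spriano and Zalloum [PSZ] associated a hyperbolic space, the *curtain model*, to every CAT(0) space. They asked whether quasi-isometric cobounded CAT(0) spaces have quasi-isometric curtain models, in particular when one group acts geometrically on both. Vest [Ve] gave a counterexample without coboundedness.
* Largest acylindrical actions exist for hierarchically hyperbolic groups [ABD] and free-by-cyclic groups [KP], but not for all finitely presented groups [ABO]. To our knowledge, no CAT(0) counterexample was known.

### New results

We answer these questions of Cashen and of Petyt–Spriano–Zalloum negatively. Below, $I$ is an open interval of real numbers.

**Theorem A.** *There is a group $\Gamma$ acting geometrically on proper CAT(0) spaces $Z_t$, $t\in I$, such that for $s\ne t$ there is no continuous injection $\partial_M Z_s\to\partial Z_t$.*

No equivariance is assumed in this statement.

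**Corollary B.** *Let $s\neq t$.*

1. *The spaces $\partial_M Z_s$ and $\partial_M Z_t$ are not homeomorphic. Neither are $\partial_\kappa Z_s$ and $\partial_{\kappa'}Z_t$, for any $\kappa,\kappa'$.*
2. *The curtain model of $Z_s$ does not quasi-isometrically embed in the curtain model of $Z_t$.*

*Proof.* Part 1 follows by restricting a homeomorphism to $\partial_M Z_s$. For part 2, the curtain model of a proper CAT(0) space $Z$ is a roughly geodesic hyperbolic space. Its Gromov boundary is homeomorphic to a subspace of $\partial Z$ containing $\partial_M Z$ [PSZ, Theorems B and L and the remarks following the latter]. A quasi-isometric embedding of such spaces induces a topological embedding of their boundaries, contradicting Theorem A. ∎

The group $\Gamma$ is built from a simpler group $G$.

**Theorem C.** *There is a finite 2-complex with locally CAT(0) piecewise Euclidean metrics indexed by $t\in I$, whose fundamental group $G$ and universal covers $X_t$ satisfy the following.*

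1. *For $s\ne t$, the bijection $\partial_M X_s\to\partial_M X_t$ induced by the identity map is not continuous.*
2. *There are cobounded acylindrical actions of $G$ on quasi-trees $\mathcal C_t$, $t\in I$, such that no acylindrical action on a hyperbolic space dominates two of them. In particular, $G$ has no largest acylindrical action.*

Here one action *dominates* another if the identity of $G$ is coarsely Lipschitz from the first orbit pseudometric to the second.

We do not settle the case of cubulations without factor systems.

### The idea

Cashen's example is the universal cover of the plane minus a disc, twisted by a logarithmic spiral. We realise this surface and its twist inside a cocompact space.

Tile the surface by triangles that grow exponentially but have only finitely many shapes. A flat torus contains immersed copies of a triangle at all integer scales, so a finite union of tori can carry the whole surface. Deforming the angles of the tori, in the spirit of [CK], produces the logarithmic spiral. The inner boundary of the surface follows a rank-one axis. This gives Theorem C (Sections 3–5). In Section 6 we attach hyperbolic pieces that make the Cayley graph of $G$ visible in the topology of the boundary, which gives Theorem A.

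## 2. Preliminaries

We use [BH] for CAT(0) geometry and write $\overline X=X\cup\partial X$. A finite piecewise Euclidean 2-complex is locally CAT(0) if every embedded loop in a vertex link has length at least $2\pi$. A piecewise straight path is a local geodesic if its incoming and outgoing directions are everywhere at distance at least $\pi$. At an interior point of an edge, the space of directions consists of two *poles* joined by arcs of length $\pi$, which we call *pages*.

An isometry $g$ of a proper CAT(0) space $X$ has *rank one* if it has an axis bounding no flat half-plane. Let $g^\pm$ be the endpoints of the axis, and fix $o\in X$. We need the following facts [Ba, Lemmas III.3.1 and III.3.3], [BF, Theorem 5.4].

* **(R1)** If $C\subset\overline X$ is closed and $g^-\notin C$, then $g^nC\to g^+$ uniformly as $n\to\infty$.
* **(R2)** If points $y_n\in X$ converge to a point of $\partial X\setminus\{g^+\}$, then the rays $[y_n,g^+)$ pass within a bounded distance of $o$.
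* **(R3)** The axis is strongly contracting, hence Morse.

In a group that contains $g$ and acts properly on $X$, the stabiliser of $g^+$ is virtually cyclic.

## 3. The complexes

### 3.1 A self-similar triangulation

Triangulate $\mathbb R^2$ with vertex set $\mathbb Z^2$ and edges in the directions $(1,0)$, $(0,1)$, $(-1,1)$. For an integer $N$, put
$$\delta=\frac{\log 2}{N},\qquad \alpha=\frac{2\delta}{\sqrt3},\qquad z_t(k,j)=\exp\big(j\delta+i\alpha(k+tj)\big)\in\mathbb C .$$
Give each triangle the metric of the Euclidean triangle spanned by the values of $z_t$ at its vertices. Integer translations act by similarities. Translation by $(1,0)$ is an isometry, and translation by $(0,N)$ doubles lengths.

As $N\to\infty$ and $t\to\frac12$, the point $(z_t(k,j)-1)/\alpha$ tends to $j\sqrt3/2+i(k+j/2)$. These limits form the equilateral lattice. We can therefore fix a large $N\ge10$ and an open interval $I\ni\frac12$ such that, for every $t\in I$:

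* every angle of every triangle exceeds $2\pi/7$;
* the six triangles around each vertex fit together to form a convex hexagon in $\mathbb C\setminus\{0\}$.

In particular, the angle sum at each vertex is exactly $2\pi$.

Use polar coordinates $(r,\theta)\in(0,\infty)\times\mathbb R$ on the universal cover of $\mathbb C\setminus\{0\}$. The piecewise affine extension of $z_t$ lifts to a map $(r_t,\theta_t)$ from $\mathbb R^2$ to this cover, with $\theta_t(k,j)=\alpha(k+tj)$. The lift is a local homeomorphism, equivariant for two free, proper, cocompact actions of $\mathbb Z^2$. It is therefore a covering map, and so a homeomorphism. By equivariance,
$$\log r_t(x,y)=\delta y+O(1),\qquad \theta_t(x,y)=\alpha(x+ty)+O(1). \tag{1}$$

Let $P=\mathbb R\times[0,\infty)$. It corresponds to the region outside a polygonal line inscribed in $\{r=1\}$. Write $v_k=(k,0)$ and $a_k=[v_k,v_{k+1}]$, and let $m_k$ be the midpoint of $a_k$. The set
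$$\rho_k^t=P\cap\{\theta_t=\alpha(k+\tfrac12)\}$$
is a straight ray for the metric with parameter $t$. It leaves $a_k$ perpendicularly at $m_k$ and then stays in the interior of $P$.

**Lemma 3.1.** *If $s<t$ and $k\le l$, then $\rho^s_k$ meets $\rho^t_l$.*

*Proof.* By (1), along $\rho_k^s$ we have $y\to\infty$ and $\theta_t-\theta_s=\alpha(t-s)y+O(1)$. So $\theta_t$ starts at $\alpha(k+\frac12)$ and tends to $+\infty$. It therefore takes the value $\alpha(l+\frac12)$. ∎

### 3.2 A complex of tori

Let $A$ be the triangulated annulus obtained from $\mathbb R\times[0,N]$ by identifying $(x,y)$ with $(x+N,y)$. Its bottom edges are the $a_k$. Its top edges are $b_k=[w_k,w_{k+1}]$, where $w_k=(k,N)$. If $\ell$ is the length of $a_k$, then $b_k$ has length $2\ell$.

For each triangle $\Delta$ of $A$, let $T_\Delta$ be the Euclidean plane modulo the lattice spanned by the side vectors of $\Delta$. This torus has one vertex, one loop for each side of $\Delta$, and two triangular cells, $\Delta$ and its rotation through $\pi$. Form a complex $K_t$ from these tori as follows.

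1. Identify all their vertices to one point.
2. For each edge shared by two triangles of $A$, identify the two corresponding loops, respecting orientations.
3. Wrap the loop $b_k$ twice around the loop $a_k$, by the locally isometric double covering that preserves the base point and orientation.

The underlying complex does not depend on $t$. Its fundamental group $G$ is generated by the oriented edges of $A$. The relations are $ab=ba=c$ whenever $abc^{-1}$ bounds a triangle, as in the presentations of Dicks and Leary [DL], together with $b_k=a_k^2$.

Let $X_t$ be the universal cover of $K_t$, with base vertex $o$. The identity $X_s\to X_t$ is affine on cells, $G$-equivariant and bi-Lipschitz.

**Proposition 3.2.** *The complex $X_t$ is CAT(0).*

*Proof.* Let $\mathbb T=\mathbb R^2/(N\mathbb Z)^2$, with its triangulation. The angles of its triangles are well defined. The link $\Lambda$ of the vertex of $K_t$ has one vertex for each oriented edge of $\mathbb T$, and two kinds of edges.

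* A corner of a triangle $uvw$ at $v$ gives two *short edges*, each of length equal to its angle. One joins $\overrightarrow{vu}$ to $\overrightarrow{vw}$. The other joins $\overrightarrow{uv}$ to $\overrightarrow{wv}$.
* The midpoint of $b_k$ is sent to the vertex of $K_t$. This gives two *long edges*, of length $\pi$, each joining the two orientations of $a_k$.

Let $\Lambda_0$ be the union of the short edges. Forgetting orientations makes $\Lambda_0$ a double cover of the medial graph $M$ of $\mathbb T$, which has a vertex for each edge and an edge for each corner. The lift of $M$ to the plane is the 1-skeleton of the trihexagonal tiling. Each triangle of this tiling has metric length $\pi$, and each hexagon has metric length $2\pi$.

The only embedded loops with at most six edges in the trihexagonal tiling are its triangles and hexagons. To see this, draw the tiling with regular tiles. A loop enclosing no hexagon is a triangle, since triangles share no edges. A loop enclosing a hexagon has at least the perimeter of that hexagon, with equality only for the hexagon itself.

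Since $N\ge10$, loops in $M$ with at most six edges lift to loops in the plane. Hence an immersed loop in $M$ with at most six edges is one of the following: a triangle, a hexagon, a triangle traversed twice, or two triangles with a common vertex. The last three have length $2\pi$. Any loop with at least seven edges has length greater than $2\pi$. A single triangle does not lift to a loop in $\Lambda_0$, because its lifts are halves of the vertex link of $T_\Delta$. So all embedded loops in $\Lambda_0$ have length at least $2\pi$.

An embedded loop in $\Lambda$ with at least two long edges also has length at least $2\pi$. If it has exactly one long edge, the rest of it projects to a nontrivial closed path in $M$ without backtracking. This path contains an embedded loop, so its length is at least $\pi$. The total is again at least $2\pi$. ∎

## 4. The spiral and its axis

### 4.1 Mapping the half-plane into the complex

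A triangle of $P$ between the rows $qN$ and $(q+1)N$ corresponds, modulo $(N\mathbb Z)^2$, to a triangle $\Delta$ of $A$. It is isometric to $2^q\Delta$. Place $2^q\Delta$ in the universal cover of $T_\Delta$ with its vertices at lattice points, and project to $T_\Delta$. Each side wraps $2^q$ times around the corresponding loop.

These maps agree on common edges. On the row $qN$ this holds because $2^{q-1}$ turns around $b_k$ are $2^q$ turns around $a_k$. We obtain a map $P\to K_t$ that does not depend on $t$ and is invariant under translation by $(N,0)$. Choose a lift $f\colon P\to X_t$. There is $g\in G$, also independent of $t$, such that
$$f(x+N,y)=g\,f(x,y).$$

**Lemma 4.1.** *Each $f(\rho_k^t)$ is a geodesic ray in $X_t$.*

*Proof.* The directions at an interior point $p$ of $P$ form a circle of length $2\pi$. This circle maps to the graph of directions at $f(p)$, preserving lengths of paths. The map is locally injective, for two reasons. Each map $T_\Delta\to K_t$ is injective on every space of directions. Also, adjacent triangles of $P$ map to different tori, which share no 2-cell.

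In a graph with no embedded loop shorter than $2\pi$, an immersed path of length $\pi$ is a shortest path. So opposite directions at $p$ go to directions at distance $\pi$. Thus $f(\rho_k^t)$ is a local geodesic, hence a geodesic. ∎

### 4.2 The axis

The three triangles of $A$ at the top vertex $w_k$ form a convex polygon with angle $\pi-\alpha$ at $w_k$. Let $p_k\in b_{k-1}$ and $q_k\in b_k$ be the points at distance $\ell/2$ from $w_k$. The segment $[p_k,q_k]$ cuts off an isosceles triangle with base angles $\alpha/2$.

Map this isosceles triangle to $K_t$ by the natural map $A\to K_t$, and lift it so that $w_k$ goes to $f(v_k)$. Its base becomes a path $\sigma_k$ from $f(m_{k-1})$ to $f(m_k)$. The paths $\sigma_k$, $k\in\mathbb Z$, concatenate to a path $Y$, and $g\sigma_k=\sigma_{k+N}$.

**Proposition 4.2.** *The path $Y$ is a geodesic line that bounds no flat half-plane. Thus $g$ has rank one in $X_t$. The nearest-point projection of $f(\rho^t_k)$ to $Y$ is the point $f(m_k)$.*

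*Proof.* Where the interior of $\sigma_k$ crosses an edge, it passes straight from one torus to another. So it is locally geodesic there.

The points $q_k$ and $p_{k+1}$ lie one quarter and three quarters of the way along $b_k$. They are the two distinct preimages of the midpoint of $a_k$. Hence $\sigma_k$ and $\sigma_{k+1}$ meet $f(m_k)$ in different pages. They make angle $\alpha/2$ with opposite poles, so their directions are at distance $\pi$. Therefore $Y$ is a geodesic.

The ray $f(\rho_k^t)$ leaves $f(m_k)$ through the middle of a third page. It makes angle $\pi/2+\alpha/2$ with both directions of $Y$. This proves the claim about projections.

Suppose $Y$ bounds a flat half-plane $H$. The directions of $H$ at $f(m_0)$ form a path joining the two directions of $Y$. This path contains a pole, which points to $v=f(v_k)$ for $k=0$ or $k=1$. A geodesic running along an edge cannot leave it at an interior point. So the ray of $H$ in this direction reaches $v$, and $v$ is an interior point of $H$. The directions of $H$ at $v$ form an embedded circle $C\subset\Lambda$ of length $2\pi$. By convexity, $C$ contains the direction from $v$ to every point of $Y$.

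Just after $f(m_k)$, the path $\sigma_{k+1}$ lies in a lift of the triangle of $A$ with side $b_k$. In this lift $w_{k+1}$ goes to $f(v_{k+1})$, so the midpoint of $b_k$ goes to $v$. The directions from $v$ to these points of $\sigma_{k+1}$ therefore lie in the interior of a long edge belonging to $a_k$. In the same way, $\sigma_{k-1}$ gives directions in the interior of a long edge belonging to $a_{k-1}$.

The circle $C$ must contain both long edges entirely. They are disjoint and each has length $\pi$, so $C$ is longer than $2\pi$. This is a contradiction. ∎

Theorems A and C(1) both rest on the following consequence.

**Proposition 4.3.** *For $s\ne t$ there are $h\in\{g,g^{-1}\}$ and $x_n\in G$ such that*
$$x_no\to h^+\ \text{ in }\overline X_s,\qquad x_no\to h^-\ \text{ in }\overline X_t .$$

*Proof.* The statement is symmetric, so assume $s<t$. By Lemma 3.1, the rays $\rho^s_{-nN}$ and $\rho^t_{nN}$ meet. Hence there is a point
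$$y_n\in g^{-n}f(\rho_0^s)\cap g^{n}f(\rho^t_0).$$
In $X_t$, the geodesic ray $f(\rho_0^t)$ starts on the axis and leaves it at once. So its closure contains neither $g^+$ nor $g^-$. The same holds for $f(\rho_0^s)$ in $X_s$. By (R1), $y_n\to g^-$ in $\overline X_s$ and $y_n\to g^+$ in $\overline X_t$. Take $h=g^{-1}$ and choose $x_no$ at uniformly bounded distance from $y_n$. ∎

## 5. Proof of Theorem C

**Part 1.** Take $h$ and $x_n$ from Proposition 4.3. Pass to a subsequence such that $x_n^{-1}o$ converges in both $\overline X_s$ and $\overline X_t$. The group $G$ contains $\mathbb Z^2$, so the orbit of $g^+$ is infinite. We can therefore choose a conjugate $c$ of $g$ such that, in both spaces, $c^+$ differs from $\lim x_n^{-1}o$.

By (R2), in both spaces the ray $[o,x_nc^+)$ passes uniformly close to $x_no$. So the Morse points $x_nc^+$ converge to $h^+$ in $\partial X_s$ and to $h^-$ in $\partial X_t$. The bijection induced by the identity sends $x_nc^+$ to $x_nc^+$ and $h^+$ to $h^+$. It is discontinuous at $h^+$.

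**Part 2.** Let $\pi_t\colon X_t\to\mathbb R$ be the projection to $Y$, parametrised at constant speed so that $\pi_t(f(m_k))=k$.

Since $G$ is torsion-free, the maximal virtually cyclic subgroup containing $g$ is cyclic. It preserves a line parallel to $Y$. The translates of this line, with their nearest-point projections, satisfy the projection axioms of Bestvina, Bromberg and Fujiwara. Their construction [BBF, Theorems A, B and H] gives a cobounded action of $G$ on a quasi-tree $\mathcal C_t$. It contains isometric copies of these lines, with the same mutual projections up to uniformly bounded error. In particular:

$(*)$ The function $x\mapsto\pi_t(xo)$ on $G$ is coarsely Lipschitz for the orbit pseudometric of $\mathcal C_t$.

The stabiliser of each line acts properly and cocompactly on it, and distinct lines have trivial common stabiliser. These conditions imply that the action on $\mathcal C_t$ is acylindrical [BBFS, Theorem 6.4].

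Define $u\colon\mathbb Z\times\mathbb Z_{\ge0}\to G$ by $u(k,j)\,o=f(k,j)$. The map $f$ sends each triangle of $P$ into a flat covering one of the finitely many tori $T_\Delta$. The subgroup $\pi_1(T_\Delta)\cong\mathbb Z^2$ has bounded orbits in every acylindrical action on a hyperbolic space, because it is neither virtually cyclic nor contains a non-abelian free group [Os, Theorem 1.1]. This has two consequences.

* The map $u$ is Lipschitz for the orbit pseudometric of every such action.
* By $(*)$, the function $\pi_t\circ f$ has uniformly bounded oscillation on the triangles of $P$.

By (1), the ray $\rho^t_l$ with $l=\lfloor k+tj\rfloor$ passes within a bounded number of triangles of $(k,j)$. On this ray $\pi_t\circ f=l$, by Proposition 4.2. Therefore
$$\pi_t\big(u(k,j)\,o\big)=k+tj+O(1). \tag{2}$$

Suppose an acylindrical action on a geodesic hyperbolic space dominates both $\mathcal C_s$ and $\mathcal C_t$, with $s\ne t$. The linear forms $k+sj$ and $k+tj$ are independent. By $(*)$ and (2), the Lipschitz map $u$ gives a quasi-isometric embedding of a Euclidean half-plane into that hyperbolic space. This is impossible. ∎

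## 6. Proof of Theorem A

We enlarge $G$ so that the Morse boundary contains 2-spheres whose pattern of intersections records the Cayley graph of $G$. Every continuous injection will have to preserve this pattern. We omit the subscript $t$ until the end.

### 6.1 A rigid graph

Let $\Sigma_0\subset G\setminus\{1\}$ be a finite symmetric generating set with at least six elements, and put $\Sigma=(\Sigma_0\cup\Sigma_0^2)\setminus\{1\}$. In the Cayley graph for $\Sigma$, the ends of each $\Sigma_0$-edge are joined by at least five edge-disjoint paths of length two. So this graph stays connected when any two edges are removed.

Define a graph $\Theta$ with vertex set $G\times\Sigma$. Each set $\{x\}\times\Sigma$ spans a complete graph, the *clique at $x$*. In addition, $(x,c)$ is joined to $(xc,c^{-1})$ by an edge, called a *connector*.

Fix a graph with vertex set $\Sigma$ and no nontrivial automorphism. Such graphs exist on any finite set of at least six vertices. Colour the corresponding edges of each clique red, and all other edges of $\Theta$ blue. The group $G$ acts freely on the vertices and edges of $\Theta$, preserving colours.

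**Lemma 6.1.** *The graph $\Theta$ stays connected when any two vertices are removed. Every injective colour-preserving graph morphism $\Theta\to\Theta$ is given by an element of $G$.*

*Proof.* Removing two vertices leaves each clique nonempty and connected, and destroys at most two connectors. This proves the first claim.

Since $\Theta$ is connected and regular of finite degree, an injective morphism is an automorphism. The connectors are exactly the edges lying in no triangle, so the automorphism permutes the cliques. It preserves red edges, so it has the form $(x,c)\mapsto(\varphi(x),c)$. It preserves connectors, so $\varphi(xc)=\varphi(x)c$. Thus $\varphi$ is a left translation. ∎

### 6.2 The group $\Gamma$ and the space $Z$

Assign three new *letters* to each red edge and two to each blue edge, $G$-equivariantly. Give each letter a *position* in $G$. The letters of an edge in the clique at $x$ have position $x$. The two letters of a connector between the cliques at $x$ and $xc$ have positions $x$ and $xc$.

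For a vertex $v$ of $\Theta$, let $\tau_v$ be the set of letters on the edges at $v$. Each letter lies in exactly two of these sets. If $v=(x,c)$, then one letter of $\tau_v$ has position $xc$ and the rest have position $x$.

Let $R$ be the free product of groups of order two, one generated by each letter. Put $\widehat G=R\rtimes G$. This is the free product of $G$ with finitely many groups of order two.

Form a space $\widehat X$ from the disjoint union $R\times X$. For each $w\in R$ and each letter $r$, with position $x$, join $(w,xo)$ to $(wr,xo)$ by a single *new edge* of length one, labelled $r$. This is a tree of copies of $X$. It is a proper two-dimensional CAT(0) complex on which $\widehat G$ acts geometrically. We identify $X$ with $\{1\}\times X$.

For $v=(x,c)$, let $F_v=\langle\tau_v\rangle\le R$. Let $E_v\subset \widehat X$ be the union of the geodesic segments $\{w\}\times[xo,xco]$, for $w\in F_v$, and the new edges between them with labels in $\tau_v$. This is a convex tree. It is equivariantly isometric to the Cayley tree of $F_v$, where one letter has length $1+2d(o,co)$ and the others have length one. Its boundary is a Cantor set.

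Stacking right-angled dodecahedra along opposite faces gives compact right-angled polyhedra in $\mathbb H^3$ with arbitrarily many faces, each having at most six sides. So one of them has $3|\Sigma|$ faces of which no two are adjacent or have a common adjacent face. For $v=(1,c)$, let $W_v$ be a copy of its reflection group. Embed $F_v$ in $W_v$ by sending the letters of $\tau_v$ to reflections in distinct chosen faces.

Let $D_v$ be the Davis cube complex of $W_v$. Give the edges labelled by $\tau_v$ their lengths in $E_v$, and all other edges length one, so that cubes become Euclidean boxes. Links are unchanged, so $D_v$ is CAT(0). It is Gromov hyperbolic, its boundary is a 2-sphere, and it contains $E_v$ as a convex subcomplex.

Let $\Gamma$ be obtained by amalgamating $\widehat G$ with $W_v$ over $F_v$, for each of the finitely many vertices $v=(1,c)$. This group does not depend on $t$. By equivariant gluing [BH, Theorem II.11.18], it acts geometrically on a proper CAT(0) space $Z=Z_t$. This is a tree of spaces over the Bass–Serre tree $\mathcal T$. Its vertex spaces are convex copies of $\widehat X$ and of the $D_v$, joined by copies of $E_v\times[0,1]$.

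Put $D_{(x,c)}=xD_{(1,c)}$. We call the $\Gamma$-translates of the spheres $\partial D_v\subset\partial Z$ *marked spheres*.

**Lemma 6.2.** *Let $E\ne E'$ be $W_v$-translates of $E_v$ in $D_v$. Then $\partial E\cap\partial E'=\emptyset$, and some ball of uniformly bounded radius meets every geodesic from $E$ to $E'$.*

*Proof.* The convex subcomplexes $E$ and $E'$ are disjoint. If two hyperplanes crossed both, the bridge between $E$ and $E'$ would contain the product of an edge with a two-edge path of $E$. Then some face would be adjacent to two chosen faces, which is excluded. So the projection of $E'$ to $E$ has uniformly bounded diameter. Both claims follow from hyperbolicity. ∎

**Lemma 6.3.** *The marked spheres and the points $g^\pm$ lie in $\partial_MZ$.*

*Proof.* By Lemma 6.2, the quasiconvex subgroup $F_v$ is almost malnormal in $W_v$. So $W_v$ is hyperbolic relative to $F_v$ [Bo, Theorem 7.11]. For any finitely generated group $B$ containing $F_v$, the amalgam $B*_{F_v}W_v$ is then hyperbolic relative to $B$ [Da, Theorem 0.1]. Also, $\widehat G$ is hyperbolic relative to $G$. Relative hyperbolicity is transitive [DS, Corollary 1.14], so $\Gamma$ is hyperbolic relative to $G$.

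By [Tr, Corollary 6.8], a finitely generated undistorted subgroup of $\Gamma$ is stable if its intersection with each conjugate of $G$ is stable in that conjugate. The groups $W_v$ and $\langle g\rangle$ act cocompactly on convex subsets of $Z$, so they are undistorted. The retraction $\Gamma\to G$ killing $R$ and all the $W_v$ shows that $W_v$ meets every conjugate of $G$ trivially. The group $\langle g\rangle$ is stable in $G$ by (R3). It meets the other conjugates trivially, since $G$ is almost malnormal. So both groups are stable, and all geodesic rays in $D_v$ and $Y$ are Morse. ∎

### 6.3 Recognising the marked spheres

**Lemma 6.4.** *Every subspace $Q\subset\partial Z$ homeomorphic to $S^2$ is a marked sphere.*

*Proof.* Each edge $e$ of $\mathcal T$ divides $Z$ into two closed convex halves, meeting in a tree $E_e$ in the middle of the edge space. The boundaries of the halves are closed, cover $\partial Z$, and meet in the Cantor set $\partial E_e$. The complement in $S^2$ of a compact totally disconnected set is connected and dense. So $Q$ lies in the boundary of exactly one half. Orient $e$ towards that half.

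No two edges point away from each other. Hence either all edges point towards one vertex, or $\mathcal T$ contains a directed ray.

In the first case, $Q$ lies in the boundary of a vertex space. The boundary of $\widehat X$ is an inverse limit of metric spheres in a 2-complex. These have dimension at most one, so $\partial\widehat X$ does too, and it cannot contain $Q$. Thus $Q$ lies in a marked sphere. By invariance of domain, it equals that sphere.

In the second case, let $e_1,e_2,\dots$ be the directed ray, and choose $z\in Z$ behind $e_1$. For each $\xi\in Q$, the ray $[z,\xi)$ crosses every $E_{e_n}$. Otherwise $\xi$ would lie in
$$\partial E_{e_n}\cap\partial E_{e_{n+1}}\cap\partial E_{e_{n+2}}$$
for some $n$. Two of these three edges meet a common Davis complex, so this contradicts Lemma 6.2. By that lemma again, all the rays $[z,\xi)$ meet a common sequence of balls of bounded radius going to infinity. By convexity of the metric, the rays coincide. Then $Q$ is a point, a contradiction. ∎

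Let $\Omega$ be the graph whose vertices are the marked spheres, two being joined when they intersect. Colour an edge red if the intersection is infinite, and blue otherwise.

**Lemma 6.5.** *The map $v\mapsto\partial D_v$ identifies $\Theta$ with an induced coloured subgraph of $\Omega$. Every injective colour-preserving graph morphism $\Theta\to\Omega$ has the form $v\mapsto\gamma\,\partial D_v$ for some $\gamma\in\Gamma$.*

*Proof.* If two marked spheres meet, their intersection lies in $\partial E_e$ for every edge $e$ of $\mathcal T$ between their vertices. By Lemma 6.2, the two Davis complexes are attached to the same copy of $\widehat X$. The intersection of the spheres is the intersection of the boundaries of the two attaching trees.

Every new edge separates $\widehat X$, and every ray in an attaching tree crosses infinitely many new edges. Two such rays are asymptotic exactly when they eventually cross the same new edges. So the two attaching trees meet a common copy of $X$. After translating, the spheres are $\partial D_v$ and $\partial D_{v'}$ for vertices $v,v'$ of $\Theta$.

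The same description identifies $\partial D_v\cap\partial D_{v'}$, for any $v\ne v'$, with the set of infinite reduced words in $\tau_v\cap\tau_{v'}$. This set is empty if $v$ and $v'$ are not adjacent. It has two points for a blue edge and is infinite for a red edge. This proves the first claim. It also shows that $\Omega$ is the union of the translates of $\Theta$, one for each copy of $X$ in $Z$.

Build a tree $\mathcal U$ whose nodes are the copies of $X$ and the Davis complexes in $Z$. Join two copies of $X$ when a new edge joins them. For each edge of $\mathcal T$, join its Davis complex to one chosen copy of $X$ meeting its attaching tree. Thus $\mathcal U$ is obtained from $\mathcal T$ by replacing each $\widehat X$-vertex by a tree.

Assign to each node a set of marked spheres, its *bag*. The bag of a copy of $X$ is the vertex set of its translate of $\Theta$. The bag of a Davis complex consists of its own boundary. Then:

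* each edge of $\Omega$ has both ends in some bag;
* the nodes whose bags contain a given sphere form a subtree;
* adjacent bags share at most two spheres, since each letter lies in exactly two sets $\tau_v$.

Let $\Theta'$ be the image of an injective colour-preserving morphism $\Theta\to\Omega$. It contains a triangle. By the Helly property for subtrees, this triangle lies in one bag $B$, which must belong to a copy of $X$.

Suppose a vertex $S$ of $\Theta'$ is not in $B$. Let $B'$ be the bag of the next node of $\mathcal U$ towards the subtree of $S$. Then $B\cap B'$ separates $S$ from $B\setminus B'$ in $\Omega$. The set $B\cap B'$ has at most two elements, so $B\setminus B'$ contains a vertex of the triangle. This contradicts the first part of Lemma 6.1.

So $\Theta'$ lies in a translate of $\Theta$. The second part of Lemma 6.1 finishes the proof. ∎

### 6.4 Conclusion

Let $s\ne t$, and suppose $\Phi\colon\partial_MZ_s\to\partial Z_t$ is continuous and injective. By Lemma 6.3 and compactness, $\Phi$ embeds each marked sphere. By Lemma 6.4, the image is a marked sphere. Since $\Phi$ preserves cardinalities of intersections, it induces an injective colour-preserving morphism of the intersection graphs. By Lemma 6.5, after composing $\Phi$ with an element of $\Gamma$, we have
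$$\Phi(\partial D_v)=\partial D_v\quad\text{for every vertex $v$ of }\Theta .$$

Fix distinct $c,c'\in\Sigma$. In either space, define
$$J(x)=\partial D_{(x,c)}\cap\partial D_{(x,c')}\qquad(x\in G).$$
This set is nonempty, and $\Phi(J(x))=J(x)$. All letters common to $\tau_{(x,c)}$ and $\tau_{(x,c')}$ have position $x$. So the ray from $o$ to any point of $J(x)$ passes through $xo$. Consequently, if $y_n\in G$ and $y_no$ converges to a boundary point, then any sequence of points chosen from the sets $J(y_n)$ converges to that same point.

Take $h$ and $x_n$ from Proposition 4.3. In $\partial_MZ_s$, choose $\xi_n\in J(x_n)$ and $\eta_n\in J(h^n)$. Both sequences converge to $h^+$, which lies in $\partial_MZ_s$ by Lemma 6.3. In $\partial Z_t$, however,
$$\Phi(\xi_n)\to h^-\qquad\text{and}\qquad\Phi(\eta_n)\to h^+ .$$
This contradicts the continuity of $\Phi$ at $h^+$ and proves Theorem A. ∎
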